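\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ddb}{i\partial\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title[Ricci flat metrics and steady solitons on vector bundles]{Ricci flat metrics and steady Ricci solitons on vector bundles of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
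\keywords{Ricci solitons, Ricci flat metrics, vector bundles, converse soul question}
\subjclass[2020]{53C25, 32Q25 (53E20)}

\begin{document}

\begin{abstract}
Every stably complex vector bundle over a sphere $S^\ell$, $\ell\geq3$, whose rank exceeds a bound depending only on $\ell$ is shown to carry a complete Ricci flat metric with Euclidean volume growth and a complete steady Ricci soliton. For $\ell\not\equiv0,1 \bmod 8$ this covers all bundles of large rank. Over homogeneous spaces of corank at most one, the bundles which stably carry a steady K\"ahler Ricci soliton are determined. The construction rests on an estimate for the K\"ahler potential at all scales.
\end{abstract}

\maketitle

\section*{Introduction}

A Riemannian manifold is a \emph{steady gradient Ricci soliton} if $\Ric+\operatorname{Hess}u=0$ for some function $u$. The soliton is \emph{non-trivial} unless the metric is Ricci flat. A basic question is which vector bundles carry a complete solution of this equation.

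Many known examples come from a reduction to ordinary differential equations. This applies to the Ricci flat metrics in \cite{BS}, \cite{St}, \cite{Bo} and to the solitons of Dancer-Wang \cite{DW}, Stolarski \cite{Sto}, Appleton \cite{Ap} and Wink \cite{W1}. In \cite{W2} Wink used an estimate on the soliton potential to obtain solitons on line bundles over products of Fano K\"ahler Einstein manifolds and on the bundles induced by the Hopf fibrations. These include a few bundles over $S^4$ and $S^8$. However, only finitely many bundles of a given rank over $S^{4j}$ are homogeneous, so cohomogeneity one methods miss almost all bundles of large rank.

More is known for curvature inequalities. All bundles of large rank over a sphere have complete metrics of positive Ricci curvature, see \cite{BW}. By a theorem of Rigas \cite{Ri}, every bundle over a sphere has a complete metric of nonnegative sectional curvature after adding a trivial summand whose rank depends on the bundle. Gonz\'alez-\'Alvaro and Zibrowius \cite{GZ} extended this to many homogeneous spaces. This paper proves results of this type for the Ricci flat and steady soliton \emph{equations}. Over spheres the rank bound is independent of the bundle.

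\begin{maintheorem}\label{A}
For every $\ell\geq3$ there is a number $r(\ell)$ with the following property. The total space of every stably complex real vector bundle of rank at least $r(\ell)$ over $S^\ell$ carries a complete Ricci flat metric with Euclidean volume growth, and a complete non-trivial steady gradient Ricci soliton.

If $\ell\not\equiv0,1\bmod 8$, this applies to every vector bundle of rank at least $r(\ell)$.
\end{maintheorem}

For example, all bundles of one fixed rank over $S^4$ are covered, however large their Pontryagin class is. For more general bases, the obvious topological obstruction to a K\"ahler solution is stably the only one.

\begin{maintheorem}\label{B}
Let $M=G/H$, where $G$ is a compact simply connected Lie group and $H$ is a closed connected subgroup with $\rank G-\rank H\leq1$. For a real vector bundle $E\to M$ the following are equivalent.
\begin{enumerate}
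\item $TM\oplus E$ is stably isomorphic to a complex vector bundle with $c_1=0$.
\item Some $E\times\R^k$ carries a complete Ricci flat K\"ahler metric with Euclidean volume growth.
\item Some $E\times\R^k$ carries a complete non-trivial steady gradient K\"ahler Ricci soliton.
\end{enumerate}
\end{maintheorem}

The possible bases include all flag manifolds and all simply connected homogeneous spaces of positive curvature. Over $\C P^\ell$ condition (a) just says that the total space is spin.

The solitons in both theorems are products of a Ricci flat metric with the Bryant soliton or the cigar, so the work lies in the Ricci flat case. The method is complex analytic and says nothing about total spaces which are not stably complex.

Let $X=\Spec R$ be an affine variety and let $\C=R_0\subset R_1\subset\ldots$ be an exhaustive multiplicative filtration of $R$ such that $\gr R$ is a finitely generated domain. Then $Y=\Spec\gr R$ is called a \emph{cone at infinity} of $X$. The leading form of $g\in R$ is denoted by $g_0\in\gr R$.

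\begin{maintheorem}\label{C}
Let $X$ be a smooth affine variety with trivial canonical bundle which has a cone at infinity $Y$ with rational singularities. Let $g$ be a non-constant regular function on $X$ with smooth zero divisor such that $(Y,\dv g_0)$ is log canonical, and set
\[ X_d=\{y_0^d=g\}\subset X\times\C. \]
Then there is an integer $k$ such that, for all $d\geq1$, $X_d\times\C^k$ carries a complete Ricci flat K\"ahler metric with Euclidean volume growth.
\end{maintheorem}

Applying this to the second coordinate on $X\times\C$ shows that some $X\times\C^k$ carries such a metric, with no function $g$ required. In contrast to the theorem of Tian-Yau \cite{TY}, the cone $Y$ need not admit a Ricci flat cone metric. The fact that $k$ does not depend on $d$ gives the uniform rank in Theorem \ref{A}.

The proof writes $X_d\times\C^k$ as the graph of a polynomial and degenerates it to a product $W\times\C$. For $\C^n$ such degenerations were used by Li \cite{Li}, Conlon-Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sz}. Here the polynomial is chosen, in the spirit of Boyer-Galicki-Koll\'ar \cite{BGK}, so that $W$ has a Ricci flat cone metric for every $d$. The singularities of $W$ are not isolated in general. The complete metric is a limit of rescaled Cheng-Yau metrics, an idea which was carried out for rank one symmetric spaces by Kan \cite{Kan}. The estimate that controls the limit follows the decay scheme of Chiu-Sz\'ekelyhidi \cite{CS}. The problem of prescribing a singular Ricci flat cone at infinity is also the subject of the recent preprint \cite{Pre}, which may overlap with section \ref{S2} and is not used here.

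\vspace{2mm}

\textit{Structure of the paper.} The cone $W$ is constructed in section \ref{S1}. Section \ref{S2} contains the estimate on the potential, theorem \ref{Estimate}, and the proof of Theorem \ref{C}. Theorems \ref{A} and \ref{B} are deduced in section \ref{S3}.

\section{The model cone}\label{S1}

\subsection{Preliminaries}\label{Prelim}

Let $X$, $Y$, $g$ be as in Theorem \ref{C}. The variety $\mathcal Y=\Spec\bigoplus_jR_js^j$ is graded with $\deg s=1$. It satisfies $\{s=0\}=Y$ and $\{s\neq0\}=X\times\C^*$, so it is normal and Cohen-Macaulay. If $\Omega_X$ is an algebraic volume form on $X$, then $s^A\Omega_X\wedge ds$ has neither zeros nor poles for a suitable $A\in\Z$. Hence $\mathcal Y$ and $Y$ are Gorenstein, $Y$ has canonical singularities, and $Y$ has a volume form of weight $A$.

Set $e=\deg g$. After multiplying $X$ by copies of $\C$ of weight one, one may assume $A>e$. Let $N$ be a large multiple of the degrees of a set of generators of $\gr R$, and put
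\[ k=N-1,\qquad D=N(A-e),\qquad m=\dim X+k-1. \]
Choose $p\in R_D$ with general leading form $p_0$. Give $y_0$ the weight $e/d$ and $y_1,\ldots,y_k$ the weight $D/N$. Define
\[ \mathcal T=\{y_0^d=gs^e\}\subset\mathcal Y\times\C^{k+1},\qquad F=y_1^N+\ldots+y_k^N+ps^D,\qquad W=\{s=F=0\}\subset\mathcal T. \]
The fibre $T_s$ of $\mathcal T$ over $s=1$ is $Z=X_d\times\C^k$. The cone $W$ has dimension $m$. Taking residues gives a volume form on $W$ of weight
\[ I=A+\frac ed-e+\frac{kD}{N}-D=\frac ed, \]
and a relative volume form $\Omega_{T_s}$ of weight $D+I$.

The group $\Gamma=\Z_d\times\Z_N^k$ acts on the $y_i$ by roots of unity. With $\xi_i=y_i^N$ one has
\[ W'=W/\Gamma=\{\xi_1+\ldots+\xi_k+p_0=0\}\cong Y\times\C^{k-1}, \]
and all weights on $W'$ are integers. The branch divisor of $W\to W'$ is
\[ \Delta=\Theta+\left(1-\tfrac1d\right)\dv g_0,\qquad\text{where }\ \Theta=\left(1-\tfrac1N\right)\Xi\ \text{ and }\ \Xi=\sum_{i=1}^k\dv\xi_i. \]

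The pair $(W'\setminus0,\Xi+\dv g_0)$ is log canonical. To see this, pass to a log resolution of $(Y,\dv g_0)$. Any $k-1$ of the $\xi_i$ are fibre coordinates. At a point of $W'\setminus0$ where all $\xi_i$ vanish, $p_0$ vanishes and the point does not lie over the vertex of $Y$. There Bertini's theorem gives normal crossings.

In particular $\Xi+\dv g_0$ is reduced. Thus $W$ is regular in codimension one and, being Cohen-Macaulay, it is normal. By homogeneity $T_0$ and $\mathcal T$ are normal too.

Let $B=(W'\setminus0)/\C^*$ and let $L$ be the ample $\Q$-divisor class of degree one. A homogeneous boundary $\Theta'$ on $W'$ induces a boundary $\Theta'_B$ on $B$, which includes the branch divisor of the $\C^*$-action. The pair $(B,\Theta'_B)$ is klt, or log canonical, if and only if $(W'\setminus0,\Theta')$ is. Hence $(B,\Delta_B)$ is a log Fano pair with $-(K_B+\Delta_B)\sim_\Q IL$, and $W$ is klt. The coefficients of $\Delta_B$ have the form $1-1/j$.

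\subsection{An estimate on the stability threshold}

\begin{proposition}\label{Stable}
There is $N$, independent of $d$ and as large as desired, such that $(B,\Delta_B)$ is uniformly K-stable.
\end{proposition}

\begin{proof}
For a boundary $\Theta'$ set $\delta(\Theta')=\inf_\nu A_{B,\Theta'_B}(\nu)/S_L(\nu)$. Here $\nu$ runs over the divisorial valuations, $A_{B,\Theta'_B}$ is the log discrepancy and $S_L$ is the expected order of vanishing. By \cite{FO}, \cite{BJ} it suffices to show $\delta(\Delta)>I=e/d$.

The function $\delta$ is concave, decreasing, and nonnegative on log canonical boundaries. Since $\Delta=(1-\frac1d)(\Theta+\dv g_0)+\frac1d\Theta$, it follows that $\delta(\Delta)\geq\delta(\Theta)/d$. So it is enough to prove $\delta(\Theta)>e$, a condition which does not involve $d$.

Let $\Theta_j=(1-\frac1k)\sum_{i\neq j}\dv\xi_i$. Comparing coefficients gives $\Theta\leq\frac34\Xi+\frac1{4k}\sum_j\Theta_j$. By symmetry $\delta(\Theta)\geq\frac14\delta(\Theta_k)$, and it remains to show that $\delta(\Theta_k)\to\infty$ as $N\to\infty$.

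The pair $(B,\Theta_{k,B})$ is log Fano with anticanonical class $(A+\frac{k-1}kD)L$. If it is K-semistable, then $\delta(\Theta_k)\geq D/2$. Otherwise, by Zhuang \cite{Zh}, the infimum can be taken over valuations which are invariant under the torus that scales $\xi_1,\ldots,\xi_{k-1}$. For such a valuation, $S_L(\nu)$ is the limit of the values of $\nu$ on basis type divisors built from bases adapted to the decomposition
\[ \mathcal O(W')_j=\bigoplus_\beta(\gr R)_{j-D|\beta|}\,\xi^\beta,\qquad D\mid j,\quad j\to\infty. \]
The Hilbert function of $\gr R$ grows like $j^{\dim X-1}$. Hence these divisors have the form
\[ \Big(\frac1{mD}+o(1)\Big)\sum_{i<k}\dv\xi_i+\Big(\frac{\dim X}m+o(1)\Big)\frac{\dv f}{\deg f} \]
with $f\in\gr R$ homogeneous.

There is $c_0>0$, depending only on $Y$, such that $(Y,c_0\dv f/\deg f)$ is log canonical for all such $f$. Indeed, $Y$ is canonical and on a fixed resolution the multiplicities of $f$ are at most $C\deg f$. Therefore
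\[ \delta(\Theta_k)\geq m\cdot\min\Big\{\frac Dk,\frac{c_0}{\dim X}\Big\}, \]
which tends to infinity with $N$.
\end{proof}

Fix $N$ as in the proposition with $m>4e^2$ and $mD>3e$. This determines the number $k$ in Theorem \ref{C}. From now on $d$ is fixed as well, and constants may depend on it.

A uniformly K-stable log Fano pair has a finite automorphism group \cite{BX} and a K\"ahler Einstein metric $\omega_B$ with continuous potentials \cite{LTW}, \cite{BBEGZ}. On the regular part away from $\Delta_B$ the metric is smooth with $\Ric(\omega_B)=\omega_B$. At a general point of $\Delta_B$ it is quasi-isometric to the model conic metric \cite{GP}.

The corresponding Hermitian metric on $L$ defines a continuous, $\Gamma$-invariant function $\rho_W\geq0$ on $W$ with
\[ \rho_W(\sigma\cdot z)=|\sigma|^{2I/m}\rho_W(z),\qquad\ddb\log\rho_W=\omega_B/m. \]
Then $\ddb\rho_W$ is a Ricci flat cone metric with radius $r=\sqrt{\rho_W}$.

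\section{Growth of the K\"ahler potential}\label{S2}

\subsection{An estimate on the potential}

Embed $\mathcal T$ in $\C^l\times\C$ by homogeneous generators $(z,s)$ on which $\Gamma$ acts diagonally. Choose a $\Gamma$-invariant homogeneous polynomial $q(z)$ such that $W\setminus\{q=0\}$ is non-empty, smooth, and lies over the regular part of $B\setminus\Delta_B$. Extend $\rho_W$ to a continuous $\Gamma$-invariant function on $\C^l$ which is homogeneous under $\sigma>0$, positive away from the origin, and smooth where $q\neq0$. With coordinates $\zeta=(z,v)$ on $\C^l\times\C$ set
\[ n=m+1,\qquad Z_0=W\times\C,\qquad U=Z_0\setminus\{q=0\},\qquad\rho=\rho_W+|v|^2. \]

A \emph{scale} is a pair $\lambda=(t,a)$ with $0<t<1$, $a>0$ and $|\log a|\leq|\log t|/2m$. It defines an embedding
\[ \iota_\lambda\colon Z\to\C^l\times\C,\qquad\iota_\lambda(z)=\big(\sigma\cdot z,\ ta^mF(z,1)\big),\qquad\sigma=(t/a)^{m/I}, \]
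with image
\[ Z_\lambda=\{z\in T_\sigma,\ F(z,\sigma)=\kappa v\},\qquad\kappa=\sigma^D/ta^m. \]
The parameter $t$ is an inverse length, and $a$ measures the relative size of the two factors of $Z_0$. Indeed,
\begin{equation}\label{Change}
\rho\circ\iota_{(ct,\,ba)}=c^2\big(b^{-2}\rho_W+b^{2m}|v|^2\big)\circ\iota_{(t,a)}.
\end{equation}

As $t\to0$, both $\sigma$ and $\kappa$ tend to zero, uniformly in $a$. Thus $Z_\lambda$ converges to $Z_0$, smoothly along $U$. The volume form $\Omega_\lambda=\kappa^{-1}\Omega_{T_\sigma}$ is, up to sign, the residue of $\Omega_{T_\sigma}\wedge dv/(F-\kappa v)$, so it converges to the volume form of $Z_0$. Let $\mu_\lambda$ and $\mu_0$ be the associated measures, with a common constant factor chosen so that $(\ddb\rho)^n=\mu_0$ on $U$. Then $\iota_\lambda^*\mu_\lambda=t^{2n}\mu$ for a fixed measure $\mu$ on $Z$.

Write $Z_\lambda(R)=Z_\lambda\cap\{\rho\leq R^2\}$ and regard this also as a subset of $Z$. Let $\mathcal P$ be the space of real parts of polynomials in $v$ of degree at most two. As a space of functions on $Z$ it does not depend on $\lambda$.

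A smooth, $\Gamma$-invariant, strictly plurisubharmonic function $\phi$, defined near $Z_\lambda(1)$, is called \emph{$(\varepsilon,\eta)$-close at the scale $\lambda$} if, for some $P\in\mathcal P$,
\[ e^{-\eta}\mu\leq(\ddb\phi)^n\leq e^\eta\mu\quad\text{and}\quad|t^2\phi-P-\rho\circ\iota_\lambda|\leq\varepsilon\quad\text{on }Z_\lambda(1). \]
The main estimate says that this property passes from one scale to the next smaller one.

\begin{theorem}\label{Estimate}
There are $\tau\in(0,\frac14]$ and $C_1>0$ such that for every sufficiently small $\varepsilon>0$ there exist $\eta,t_*>0$ with the following property. Suppose that $\phi$ is $(\varepsilon,\eta)$-close at a scale $(t,a)$ with $t\leq t_*$ and $|\log a|\leq|\log t|/4m$. Then $\phi$ is $(\varepsilon,\eta)$-close at a scale $(t/\tau,a')$ with $|\log(a'/a)|\leq C_1\varepsilon$.
\end{theorem}

The proof is given in section \ref{ProofEstimate}. Below, $\Delta_\omega=\operatorname{tr}_\omega\ddb$.

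\subsection{Preparation for the proof: A uniform maximum principle}

Choose homogeneous polynomials which define a finite map $\pi_W\colon W\to\C^m$. Then $(\pi_W,F,s)$ is finite on $\mathcal T$, and $\pi=(\pi_W,v)\colon Z_\lambda\to\C^n$ is finite of bounded degree. It pulls the standard volume form back to $\pm J\Omega_\lambda$, where $J$ is the Jacobian of $(\pi_W,F,s)$. This is a homogeneous function on $\mathcal T$ which does not vanish identically on $W$.

\begin{lemma}\label{Integrable}
There is $\delta>0$ such that, for each $R$, the integral $\int_{Z_\lambda(R)}|J|^{-2\delta}\mu_\lambda$ is bounded independently of $\lambda$, including $\lambda=0$.
\end{lemma}

\begin{proof}
Choose $\delta$ so that $(W,\delta\dv J)$ is klt. This settles $\lambda=0$.

By inversion of adjunction \cite{Ka}, used twice, the pair $(\mathcal T,\dv s+\dv F+\delta\dv J)$ is log canonical near $W$, and by homogeneity everywhere. The same holds after adding a small multiple of the divisor of any homogeneous function that is non-zero on $W$. Hence every log canonical centre contains $W$. At the generic point of $W$ the pair consists of two transverse smooth divisors. Its log canonical places are therefore the monomial valuations in $s$ and $F$, which are determined by their values on these two functions.

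In a chart of a log resolution one has $s=x^b$ and $F=x^c$ up to units. Let $\alpha_i\geq0$ be the log discrepancy of $\{x_i=0\}$. All monomial valuations in the $x_i$ with $\alpha_i=0$ are log canonical places. So the vectors $(b_i,c_i)$ with $\alpha_i=0$ are linearly independent.

The integral is at most $C\kappa^{-2}\int|J|^{-2\delta}|\Omega_{T_\sigma}|^2$, taken over a bounded part of $T_\sigma\cap\{|F|\leq R\kappa\}$. Only small $\sigma$, and hence only charts with $b\neq0$, need to be considered. There the unit in $s$ can be absorbed into a coordinate. In the variables $u_i=-\log|x_i|^2\geq0$ such a chart contributes at most
\[ C\int_{b\cdot u=-\log\sigma^2}h(c\cdot u+\log\kappa^2)\,e^{-\alpha\cdot u},\qquad h(x)=e^{-x}\mathbf 1_{\{x\geq-C\}}. \]
Suppose that the $(b_i,c_i)$ span $\R^2$. Choose two indices with independent vectors which include all those with $\alpha_i=0$, and replace these two variables by $b\cdot u$ and $c\cdot u$. The integral is bounded since $h$ is integrable. Otherwise at most one $\alpha_i$ vanishes, and then $b_i>0$. Eliminate that variable, or any variable with $b_i>0$ if there is none, and use that $h$ is bounded.
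\end{proof}

Let $E\subset Z_\lambda(R)$ and $p=1+\delta/2$. By the Cauchy-Schwarz inequality the density $f_E$ of $\pi_*(\mathbf 1_E\mu_\lambda)$ satisfies
\begin{equation}\label{Density}
\int f_E^p\leq C\int_E|J|^{-\delta}\mu_\lambda\leq C\mu_\lambda(E)^{1/2}.
\end{equation}
Since $\pi(Z_0\setminus U)$ is a closed null set, H\"older's inequality then gives
\begin{equation}\label{Small}
\lim_{\epsilon\to0}\ \limsup_{t\to0}\ \mu_\lambda\big(Z_\lambda(R)\cap\{|q|\leq\epsilon\}\big)=0.
\end{equation}

The next lemma uses an auxiliary Monge-Amp\`ere equation, as in \cite{GPT}.

\begin{lemma}\label{ABP}
There is $\gamma\in(0,1)$ with the following property. Let $w$ be continuous on $Z_\lambda(R)$ and nonpositive where $\rho=R^2$. Suppose that on $\{w>0\}$ there is a K\"ahler metric with $\omega^n\leq\Lambda\mu_\lambda$ and $\Delta_\omega w\geq-K\mathbf 1_E$ as distributions. Then $w\leq C(R,\Lambda)K\mu_\lambda(E)^\gamma$.
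\end{lemma}

\begin{proof}
On a large ball in $\C^n$ solve $(\ddb\chi)^n=f_E\,d\mathrm{vol}$ with zero boundary values. By Ko{\l}odziej's theorem \cite{Ko} and \eqref{Density}, $\chi$ is continuous and $-C\mu_\lambda(E)^\gamma\leq\chi\leq0$. Approximating $f_E$ by smooth positive densities and using the inequality of arithmetic and geometric means gives
\begin{equation}\label{Aux}
\Delta_\omega(\chi\circ\pi)\geq\Lambda^{-1/n}\mathbf 1_E.
\end{equation}
Now apply the maximum principle to $w+K\Lambda^{1/n}\chi\circ\pi$.
\end{proof}

Richberg's approximation theorem \cite{Ric} will be used in the following form. A continuous plurisubharmonic function on an open subset of $Z_0$ is, on each compact set, a uniform limit of smooth functions on $\C^l\times\C$ which are strictly plurisubharmonic near that set. For small $t$ these restrict to plurisubharmonic functions on the corresponding part of $Z_\lambda$.

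\begin{lemma}\label{MeanValue}
Let $t$ be small and let $\omega=\ddb\varphi$ be a K\"ahler metric on $Z_\lambda(1)$ with $\omega^n\leq2\mu_\lambda$ and $|\varphi-\rho|\leq10^{-3}$. If $w$ is smooth and $\Delta_\omega w\geq-K$ with $K\geq0$, then
\[ \sup_{Z_\lambda(1/2)}w\leq\frac1{16}\sup_{Z_\lambda(1)}|w|+CK+C\int_{Z_\lambda(1)}|w|\,\mu_\lambda. \]
\end{lemma}

\begin{proof}
Let $h(x)=x$ for $x\leq\frac14$ and $h(x)=\frac14(1+\log4x)$ otherwise. As $\log\rho$ is plurisubharmonic on $Z_0$, so is $h(\rho)$. Let $\vartheta$ be a Richberg approximation of $h(\rho)$ with error less than $\epsilon=10^{-3}$, and put $b=\vartheta-\varphi-2\epsilon$. Then $b\leq0$ and $\Delta_\omega b\geq-n$. Moreover $b\geq-4\epsilon$ on $Z_\lambda(1/2)$, and $b\leq-\frac13$ where $\rho=1$.

Let $S=\sup|w|$. The function $w-S/32+3Sb$ is nonpositive where $\rho=1$, and it can only be positive on $E=\{w>S/32\}$. Lemma \ref{ABP} gives
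\[ \sup_{Z_\lambda(1/2)}w\leq\frac S{32}+12\epsilon S+C(K+S)\mu_\lambda(E)^\gamma. \]
The claim follows from $\mu_\lambda(E)\leq32S^{-1}\int|w|\,\mu_\lambda$ and Young's inequality.
\end{proof}

\subsection{Preparation for the proof: Harmonic functions on the cone}

For smooth links the results of this subsection are well known, cf. \cite{HS}. Let $\Sigma=W\cap\{r=1,\,q\neq0\}$, so that $U=\C\times(0,\infty)\times\Sigma$ with the metric $|dv|^2+dr^2+r^2g_\Sigma$.

Since $\rho$ is locally bounded, the Chern-Levine-Nirenberg inequality \cite[Ch.~III]{De}, applied to $-\log(-\log|q|)$ on a resolution, shows that $\log(-\log|q|)$ has locally finite energy near $\{q=0\}$. Its truncations give cut-off functions of arbitrarily small energy. Hence bounded functions of finite energy on $\Sigma$ belong to the completion $H^1(\Sigma)$ of $C_c^\infty(\Sigma)$. Likewise, a bounded harmonic function on $U$ has locally finite energy, and its equation can be tested against bounded functions of finite energy whose support meets $\{q=0\}$.

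\begin{lemma}\label{Gap}
There is $\Lambda>4m$ such that $\int_\Sigma|\nabla f|^2\geq\Lambda\int_\Sigma f^2$ for all $\Gamma$-invariant $f\in H^1(\Sigma)$ with mean zero.
\end{lemma}

\begin{proof}
Decompose $f$ under the circle action. The weights on $W'$ are integers, so on a non-trivial mode the unit Reeb field acts with an eigenvalue of modulus at least $m/I$. Since $(m/I)^2>4m$, only invariant functions remain. These are functions on the smooth affine variety $B^\circ=B\setminus\{q=0\}$, and $|\nabla f|^2=4m|\bar\partial f|^2_{\omega_B}$.

The infimum of the Rayleigh quotient is attained. Indeed, let $\chi$ be the function in \eqref{Aux} for $\lambda=0$. Then $\sup|\chi|-\chi\circ\pi$ is positive and superharmonic, which gives the Hardy inequality $\int_Ef^2\leq C\mu_0(E)^\gamma\int|\nabla f|^2$ for $f\in C_c^\infty(U\cap Z_0(2))$. Thus a bounded sequence in $H^1(\Sigma)$ does not concentrate near $\{q=0\}$, and $H^1(\Sigma)\to L^2(\Sigma)$ is compact.

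Let $\nu$ be the volume form of $\omega_B$. For $\psi\in C_c^\infty(B^\circ)$ and small $\epsilon$, the volume form $\nu_\epsilon=e^{-\epsilon\psi}\nu$ has Ricci form $\omega_\epsilon=\omega_B+\epsilon\,\ddb\psi>0$. Square integrable holomorphic functions on $B^\circ$ extend to $B$ and are constant. So H\"ormander's estimate \cite[Ch.~VIII]{De} gives
\begin{equation}\label{Hormander}
\inf_{c\in\R}\int(f-c)^2\nu_\epsilon\leq\int|\bar\partial f|^2_{\omega_\epsilon}\nu_\epsilon.
\end{equation}
For $\epsilon=0$ this shows that the infimum is at least $4m$.

Suppose that equality holds for some $f\neq0$ with mean zero. Then $\Delta_{\omega_B}f=-f$. Let $V=\nabla^{1,0}f$. The two sides of \eqref{Hormander} have the same derivative at $\epsilon=0$, that is,
\[ \int\big(\psi_{i\bar j}V^i\overline{V^j}+\psi(|V|^2-f^2)\big)\nu=0. \]
The Bochner formula reads $\nabla_{\bar j}\nabla_i(V^i\overline{V^j})=|\bar\partial V|^2-|V|^2+f^2$. Hence $\int\psi|\bar\partial V|^2\nu=0$ for all $\psi$, and $V$ is holomorphic on $B^\circ$.

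The field $V$ is square integrable. In codimension one the metric is smooth, or conic with angle at most $\pi$. Therefore $V$ extends across all divisors and is tangent to $\Delta_B$. As $\operatorname{Aut}(B,\Delta_B)$ is finite, $V=0$, a contradiction.
\end{proof}

\begin{proposition}\label{Harmonic}
There are $\beta\in(2,3]$ and $C$ such that the following holds. Let $u$ be a $\Gamma$-invariant harmonic function on $U\cap\{\rho<1\}$ with $|u|\leq1$. Then there are $c\in\R$ and $P\in\mathcal P$, with $c$ and the coefficients of $P$ bounded by $C$, such that
\[ R^{-2n}\int_{Z_0(R)}\big|u-P-c(m|v|^2-\rho_W)\big|\,\mu_0\leq CR^\beta\qquad\text{for }R\leq1. \]
\end{proposition}

\begin{proof}
The average $\bar u(v,r)$ over $\Sigma$ is a bounded, $O(2m)$-invariant harmonic function on the unit ball of $\C\times\R^{2m}$, away from the removable set $\{r=0\}$. Its second order Taylor polynomial has the form $P+c(m|v|^2-r^2)$, and the remainder is $O(\rho^{3/2})$.

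Let $h(v,r)=\|u-\bar u\|_{L^2(\Sigma)}$. Test the equation for $u-\bar u$ against $(u-\bar u)/\sqrt{h^2+\epsilon}$ times nonnegative functions of $(v,r)$. By lemma \ref{Gap} this gives $\mathcal Lh\geq0$ weakly on $\{r>0\}$, where $\mathcal L$ is the Euclidean Laplacian minus $\Lambda r^{-2}$.

Choose $\beta\in(2,3]$ with $\beta(\beta+2m-2)<\Lambda$. Then $\mathcal Lr^\beta\leq-r^{\beta-2}/C$ and $\mathcal L\rho^2\leq Cr^2$. So $C'r^\beta+\rho^2$ is a supersolution for large $C'$. Compare $h$ with a multiple of it, adding $\epsilon r^{2-2m}$ to deal with $\{r=0\}$. This yields $h\leq C\rho^{\beta/2}$.
\end{proof}

\subsection{Preparation for the proof: Approximate solutions}

For a K\"ahler metric $\omega$ on part of $Z_\lambda$ let $\mathcal H=\Delta_\omega|\zeta|^2$ be the trace of the Euclidean metric. If $\Ric(\omega)\geq-\omega$, the Chern-Lu inequality states that $\Delta_\omega\log\mathcal H\geq-1$.

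\begin{proposition}\label{Approx}
For every $\eta>0$ there are $t_\eta,C_\eta>0$ such that for each scale $\lambda=(t,a)$ with $t\leq t_\eta$ there is a smooth $\Gamma$-invariant function $\psi_\lambda$ with the following properties. On $Z_\lambda(2)$ the form $\omega=\ddb\psi_\lambda$ is K\"ahler Einstein with constant in $[-1,0)$, and
\[ e^{-\eta}\mu_\lambda\leq\omega^n\leq e^\eta\mu_\lambda,\qquad|\psi_\lambda-\rho|\leq\eta,\qquad\mathcal H\leq C_\eta. \]
For fixed $t$ these functions are defined on a common domain in $Z$, and their differences tend to zero uniformly with the difference of the parameters $a$.
\end{proposition}

\begin{proof}
For $c>0$ the function
\[ \Phi_c=n\log c-(n+1)\log\Big(1-\frac{c\rho}{n+1}\Big) \]
solves $(\ddb\Phi_c)^n=e^{\Phi_c}\mu_0$ on $U\cap\{c\rho<n+1\}$. A solution close to $\Phi_1$ will be found on $Z_\lambda$ and then rescaled. Fix a small $\delta>0$ and normalise $|q|\leq1$ on $\{\rho\leq n+3\}$.

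\emph{Step 1: Construction.} Take a regularised maximum of a Richberg approximation of $\rho$ and of $C(|\zeta|^2-C')$, and average over $\Gamma$. This gives a smooth function $\vartheta$ which, for small $t$, is plurisubharmonic on $Z_\lambda$ and satisfies there $|\vartheta-\rho|\leq\delta$ if $\rho\leq n+3$ and $\vartheta\geq n+2$ otherwise. Put $\Psi=M\chi(\vartheta)$, where $\chi$ is smooth and convex, vanishes on $(-\infty,n+1]$ and is positive elsewhere.

Given $t$, choose a smoothly bounded domain $\mathcal D=Z\cap\{|z|^2<R\}$ which contains the sets $\{\rho\circ\iota_\lambda\leq n+3\}$ for all $a$. Let $\varphi_*=-(n+1)\log(R-|z|^2)$. By Cheng-Yau \cite{CY} there is a unique solution of
\[ (\ddb\varphi)^n=e^{\varphi-\Psi}\mu_\lambda \]
on $\mathcal D$ such that $\varphi-\varphi_*$ is bounded and $\omega=\ddb\varphi$ is uniformly equivalent to the complete metric $\ddb\varphi_*$. It is $\Gamma$-invariant, and $\Ric(\omega)=-\omega+\ddb\Psi\geq-\omega$.

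The Omori-Yau maximum principle shows that $\varphi-\varphi_*$ is a $1$-Lipschitz function of $\Psi$ in the supremum norm. This gives the continuity in $a$. Applied to $\varphi-\varphi_*-\Psi$ it shows that $\varphi\geq\varphi_*+\Psi-C$ with $C$ independent of $M$. Let $c=(n+1)/(n+1+3\delta)$. Choose $M$, depending on $t$, so large that
\begin{equation}\label{Outside}
\varphi\geq|\zeta|^2+1+\sup\{\Phi_c:\rho\leq n+1+2\delta\}\quad\text{wherever }\rho\geq n+1+2\delta.
\end{equation}

\emph{Step 2: Lower bound.} Work on $\{\rho\leq n+1+2\delta\}$. Let $\vartheta'$ be a Richberg approximation of $\Phi_c$ with error less than a small $\epsilon$, and set
\[ \psi=\max\Big\{\Phi_c+\frac{\epsilon}{|\log\epsilon|}\log|q|,\ \vartheta'-2\epsilon\Big\}. \]
The first entry is the larger one where $|q|>\epsilon$, and it is irrelevant where $|q|\leq\epsilon^3$. So for small $t$ the function $\psi$ is plurisubharmonic on $Z_\lambda$, with $|\psi-\Phi_c|\leq3\epsilon$, and $(\ddb\psi)^n\geq e^{\Phi_c-\epsilon}\mu_\lambda$ where $|q|>\epsilon$.

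Where $w=\psi-\varphi-4\epsilon$ is positive one has $\omega^n\leq e^{\Phi_c-\epsilon}\mu_\lambda$, and hence $\Delta_\omega w\geq-n\mathbf 1_{\{|q|\leq\epsilon\}}$. Lemma \ref{ABP}, \eqref{Small} and \eqref{Outside} give $\varphi\geq\Phi_c-o(1)$ as $t\to0$.

\emph{Step 3: Upper bound.} Work on $\{\rho<n+1-\delta\}$, where $\Psi=0$. For $x\in Z_0$ let $\varphi^*(x)$ be the upper limit of $\varphi(x')$ as $t\to0$ and $Z_\lambda\ni x'\to x$. Comparison with the complete solution on a coordinate ball shows that $\varphi^*$ is locally bounded above on $U$.

Every neighbourhood of a point $x\in Z_0\setminus U$ contains a compact set $K\subset U$ with
\begin{equation}\label{Slice}
\varphi^*(x)\leq\sup_K\varphi^*.
\end{equation}
Indeed, choose an affine subspace of codimension $n-1$ which meets $Z_0\setminus U$ in the isolated point $x$. Let $K$ be its intersection with $Z_0$ and a small sphere about $x$. The parallel subspace through $x'$ meets $Z_\lambda$ in a set of positive dimension, and the maximum principle on this set gives \eqref{Slice}. In particular $\varphi$ is locally bounded above, uniformly for small $t$.

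Let $c'=(n+1)/(n+1-2\delta)$ and consider $\varphi-\Phi_{c'}+\epsilon\log|q|$ on $\{\rho<n+1-2\delta\}$. For fixed $\epsilon$, a positive maximum stays at a definite distance from the boundary and from $\{q=0\}$. At such a point $\ddb\varphi\leq\ddb\Phi_{c'}$, so $e^\varphi\leq(1+o(1))e^{\Phi_{c'}}$. Letting $t\to0$ and then $\epsilon\to0$ shows $\varphi^*\leq\Phi_{c'}$ on $U$. By \eqref{Slice} this holds on $Z_0$.

\emph{Step 4: Conclusion.} Steps 2 and 3 give $|\varphi-\Phi_1|\leq C\delta$ on $Z_\lambda(1)$ for small $t$. The function $\log\mathcal H+|\zeta|^2-\varphi$ tends to $-\infty$ at $\partial\mathcal D$, and its Laplacian is at least $\mathcal H-n-1$. Also $|\zeta|^2-\varphi\leq C$ by \eqref{Outside} and step 2. So its maximum is bounded, and $\mathcal H\leq C$ on $Z_\lambda(1)$.

Finally $\Phi_1=\rho+O(\rho^2)$. Choose $b^2\ll\eta$ and $\delta\ll b^2\eta$, and let $\psi_{(t,a)}$ be $b^{-2}$ times the function $\varphi$ at the scale $(bt,a)$.
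\end{proof}

\subsection{Proof of theorem \ref{Estimate}}\label{ProofEstimate}

The constants $\tau$ and $C_1$ will be determined by those in lemma \ref{MeanValue} and proposition \ref{Harmonic}. Suppose that the claim fails for a sequence $\varepsilon_j\to0$. Then there are counterexamples $\phi_j$ at scales $\lambda_j=(t_j,a_j)$, with $\eta_j$ and $t_j$ as small as desired in terms of $\varepsilon_j$. Let $\varphi_j=t_j^2\phi_j-P_j$, so that $|\varphi_j-\rho|\leq\varepsilon_j$ on $Z_{\lambda_j}(1)$.

Cover $U\cap\{\rho<1\}$ by countably many coordinate balls. Extend the coordinates to the nearby $Z_\lambda$ so that $\Omega_\lambda$ is the standard volume form. If $t_j$ is small enough, the restrictions of $\rho$ to $Z_{\lambda_j}$ and to $Z_0$ differ by $o(\varepsilon_j)$ in each ball. By the comparison principle, $\varphi_j$ differs by $O(\eta_j)=o(\varepsilon_j)$ from the solution of $(\ddb\,\cdot\,)^n=\mu_{\lambda_j}$ with the same boundary values.

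In these coordinates $\rho|_{Z_0}$ solves the same equation. By Savin's small perturbation theorem \cite{Sa} and Schauder estimates, the difference of the two solutions is $O(\varepsilon_j)$ in $C^{2,\alpha}_{\mathrm{loc}}$. Hence a subsequence of $(\varphi_j-\rho)/\varepsilon_j$ converges locally uniformly on $U\cap\{\rho<1\}$ to a $\Gamma$-invariant harmonic function $u$ with $|u|\leq1$.

Let $c$, $P$ be given by proposition \ref{Harmonic}. Put $a_j'=a_je^{c\varepsilon_j/2}$, which determines $C_1$. Since $t_j$ is small, proposition \ref{Approx} provides a function $\psi_j$ at the scale $(t_j,a_j')$ with error $\eta_j$. By \eqref{Change}, on $Z_{\lambda_j}(1)$ one has
\[ \psi_j=\rho+\varepsilon_jc(m|v|^2-\rho_W)+o(\varepsilon_j). \]
Thus $w_j=(\varphi_j-\psi_j)/\varepsilon_j-P$ is bounded by a universal constant and converges along $U$ to $u-P-c(m|v|^2-\rho_W)$. The inequality of arithmetic and geometric means gives
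\[ \Delta_{\ddb\psi_j}w_j\geq-o(1),\qquad\Delta_{\ddb\varphi_j}(-w_j)\geq-o(1). \]

Let $S(R)=\limsup_j\sup_{Z_{\lambda_j}(R)}|w_j|$. For fixed $R\leq1$ and large $j$, lemma \ref{MeanValue} applies to $\pm w_j$ at the scale $(t_j/R,a_j)$. Together with \eqref{Small} and proposition \ref{Harmonic} it yields
\[ S(R/2)\leq\tfrac1{16}S(R)+CR^\beta. \]
As $\beta\leq3$, iteration gives $S(R)\leq C_2R^\beta$ with a universal constant $C_2$.

Choose $\tau\leq\frac14$ with $C_2(2\tau)^\beta<\tau^2$. For large $j$ the set $Z_{(t_j/\tau,a_j')}(1)$ lies in $Z_{\lambda_j}(2\tau)$, and there
\[ |\varphi_j-\varepsilon_jP-\rho\circ\iota_{(t_j,a_j')}|\leq\tau^2\varepsilon_j. \]
So $\phi_j$ is $(\varepsilon_j,\eta_j)$-close at the scale $(t_j/\tau,a_j')$, a contradiction. \hfill$\Box$

\subsection{Completeness and the proof of Theorem \ref{C}}

Put $\theta=1/4m$. Fix a small $\varepsilon$ with $C_1\varepsilon\leq\theta$, and take $\eta\leq\varepsilon$ and $t_*$ from theorem \ref{Estimate}. Let $t_j=\tau^jt_0$, where $t_0\leq t_*$ is small.

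\emph{Step 1: Choice of the parameter $a$.} For each large $J$ there are a function $\phi$ and scales $\lambda_j=(t_j,a_j)$, $0\leq j\leq J$, at all of which $\phi$ is $(\varepsilon,\eta)$-close. The difficulty is that $a$ may drift out of range as theorem \ref{Estimate} is iterated. This is prevented by a shooting argument, similar to the normalisation in \cite{CW}.

For $|\log a|\leq\theta|\log t_J|+1$ let $\phi^a=t_J^{-2}\psi_{(t_J,a)}$, with $\psi$ as in proposition \ref{Approx}. Start with $a_J=a$. As long as $j>0$ and $|\log a_j|\leq\theta|\log t_j|$, use theorem \ref{Estimate} to choose $a_{j-1}$. Say that $a$ \emph{exits upwards} if some $\log a_j>\theta|\log t_j|$, and \emph{downwards} if some $\log a_j<-\theta|\log t_j|$. It has to be shown that some $a$ does not exit.

Suppose that all $a$ exit. The two end points exit in opposite directions. So there are arbitrarily close values $a$, $\tilde a$ which exit in opposite directions, and one may assume $|\phi^a-\phi^{\tilde a}|\leq\varepsilon$.

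Then $|\log(a_j/\tilde a_j)|\leq1$ as long as both numbers are defined. Indeed, by induction this quantity is at most $2$. The subset $\{v=0,\ \rho_W\leq e^{-4}\}$ of $Z_{(t_j,a_j)}$ therefore lies in the unit domains of both scales. On it, $((a_j/\tilde a_j)^2-1)\rho_W$ is within $3\varepsilon$ of a constant. For small $t_0$ the function $\rho_W$ oscillates by at least $e^{-4}/2$ on this subset. Hence $|\log(a_j/\tilde a_j)|\leq C\varepsilon\leq1$.

Assume that $a$ exits no later than $\tilde a$, say upwards at the index $i$. Then for $j\leq i$
\[ \log\tilde a_j\geq\theta|\log t_i|-1-\theta(i-j)\geq\theta|\log t_j|-1>0. \]
So $\tilde a$ cannot exit downwards, a contradiction.

\emph{Step 2: A lower bound for the metric.} Let $\mathcal H_j$ be the trace of the Euclidean metric of $Z_{\lambda_j}$ with respect to $t_j^2\,\ddb\phi$, and let $h_j$ be the supremum of $\log\mathcal H_j$ on $Z_{\lambda_j}(1/2)$. Proposition \ref{Approx} gives $h_J\leq C$. Moreover $Z_{\lambda_j}(1)\subset Z_{\lambda_{j+1}}(1/2)$ and $\mathcal H_j\leq C\mathcal H_{j+1}$.

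Let $\varphi_j=t_j^2\phi-P_j$ be within $\varepsilon$ of $\rho$. On $Z_{\lambda_j}(1)$ the function
\[ \log\mathcal H_j+|\zeta|^2-K\varphi_j \]
has Laplacian at least $\mathcal H_j-1-nK$. If its maximum lies in $\{\rho<1\}$, then $h_j\leq C(K)$. If it lies in $\{\rho=1\}$, then
\[ h_j\leq h_{j+1}+C-K(\tfrac34-2\varepsilon)\leq h_{j+1} \]
for a fixed large $K$. Hence $h_j\leq C$, independently of $j$ and $J$.

\emph{Step 3: The limit.} Let $J\to\infty$ along a subsequence for which each $a_j$ converges. The sets $Z_{\lambda_j}(1/4)$ exhaust $Z$. On each of them, step 2 and the bounds on the volume form control the K\"ahler Einstein metrics $\ddb\phi$ from above and below. Their Einstein constants are $O(t_J^2)$. By the Evans-Krylov and Schauder estimates a subsequence converges smoothly to a Ricci flat K\"ahler metric $\omega$ on $Z$. It inherits the bounds on $\mathcal H_j$ and on the volume form.

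Fix $o\in Z$. Then $\iota_{\lambda_j}(o)\to0$. Because $\mathcal H_j\leq C$, there is $c>0$ such that for large $j$ the ball $B_j$ of radius $c$ about $o$ in the metric $t_j^2\omega$ lies in the compact set $Z_{\lambda_j}(1/4)$. Hence $\omega$ is complete.

By Laplacian comparison, $w=\max\{c^2-\operatorname{dist}_{t_j^2\omega}(o,\cdot)^2,0\}$ has Laplacian at least $-C$ on $B_j$. Lemma \ref{ABP} gives $c^2\leq C\mu_{\lambda_j}(B_j)^\gamma$. So the $\omega$-ball of radius $c/t_j$ has volume at least $t_j^{-2n}/C$, and the volume growth is Euclidean. \hfill$\Box$

\section{Applications}\label{S3}

\subsection{Homogeneous vector bundles}

Let $G$ be compact and simply connected, $H$ a closed connected subgroup, $M=G/H$, and $V$ a unitary representation of $H$ with trivial determinant. The variety
\[ X=G_\C\times_{H_\C}V \]
is smooth and affine, and its canonical bundle is trivial. Since $G_\C/H_\C\cong TM$, it is diffeomorphic to the total space of $TM\oplus(G\times_HV)$.

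\begin{proposition}\label{Homogeneous}
$X$ has a cone at infinity $Y$ with rational singularities. If $g$ is a non-zero matrix coefficient of a fundamental representation of $G$ with respect to an $H$-fixed vector, then $(Y,\dv g_0)$ is log canonical.
\end{proposition}

\begin{proof}
Filter $\C[G_\C]=\bigoplus_\chi V_\chi^*\otimes V_\chi$ by the pairing of the highest weight $\chi$ with the sum of the positive coroots. By Popov \cite{Po}, the associated cone is the quotient of $\mathcal N\times\mathcal N$ by a torus $T$, where $\mathcal N=\Spec\bigoplus_\chi V_\chi$ is the multicone over the full flag manifold. Grade $\C[V]$ as usual and take $H_\C$-invariants. This gives the cone at infinity
\[ Y=(\mathcal N\times\mathcal N\times V)/\!\!/(T\times H_\C). \]
The variety $\mathcal N$ is factorial and has rational singularities \cite{KR}. Rational singularities pass to reductive quotients by Boutot's theorem \cite{Bou}, which proves the first claim.

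The divisor in $\mathcal N$ of a highest weight vector of a fundamental representation is a multicone over a Schubert variety. It also has rational singularities \cite{KR}, so it defines a log canonical pair by inversion of adjunction. The closure of every orbit in the projectivised representation contains the highest weight line. By semicontinuity, $(\mathcal N,\dv f)$ is log canonical for every non-zero $f$ in a fundamental representation.

Now $g_0=f_1\otimes f_2$ for two such vectors. So the cover $\{y_0^d=g_0\}$ of $\mathcal N\times\mathcal N\times V$ is klt for every $d$. By Boutot's theorem the corresponding cover of $Y$ has rational singularities. It is Gorenstein by section \ref{Prelim}, hence klt. Thus $(Y,(1-\frac1d)\dv g_0)$ is klt for all $d$, and the second claim follows.
\end{proof}

By Theorem \ref{C}, some $X\times\C^k$ carries a complete Ricci flat K\"ahler metric with Euclidean volume growth. No assumption on the rank of $H$ is needed here. In particular, every compact simply connected homogeneous space is homotopy equivalent to a complete Ricci flat manifold.

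\begin{proof}[Proof of Theorem \ref{B}]
Assume (a), and let $E'$ be a complex bundle with $c_1=0$ which is stably isomorphic to $TM\oplus E$. If $\rank G-\rank H\leq1$, every complex vector bundle over $M$ is stably homogeneous \cite{GZ}. Choose $V$ so that $G\times_HV$ has the stable class $E'-TM\otimes\C$. Its first Chern class vanishes, because $H^2(M;\Z)\cong\operatorname{Hom}(H,S^1)$ is torsion free. By the same isomorphism $\det V$ is trivial. As a real bundle, $TM\oplus(G\times_HV)$ is stably isomorphic to $E$. Proposition \ref{Homogeneous} and Theorem \ref{C} give (b).

Taking the product with the cigar shows that (b) implies (c). The Ricci form of a steady gradient K\"ahler Ricci soliton is exact and $H^2(M;\Z)$ is torsion free, so (c) implies (a).
\end{proof}

Every real bundle over $\C P^\ell$ is stably complex \cite{Fu}. Adding $\mathcal O(j)-\mathcal O(-j)$ changes $c_1$ by $2j$ and does not change the real stable class. So in this case (a) is equivalent to $w_2(TM\oplus E)=0$.

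\subsection{Vector bundles over spheres}

It remains to prove Theorem \ref{A}. A bundle of rank greater than $\ell$ over $S^\ell$ is determined by its stable class. Products with $\R$ raise the rank, and products with the Bryant soliton on $\R^3$ give non-trivial solitons. It therefore suffices to represent all stably complex classes by bundles of bounded rank which carry the required Ricci flat metrics.

If $4\nmid\ell$, then $\widetilde{KO}(S^\ell)$ is finite and Theorem \ref{B} suffices. Theorem \ref{B} also covers the trivial class. So let $4\mid\ell$, $G=Spin(\ell+1)$ and $H=Spin(\ell)$. Choose $V$ so that $G\times_HV$ represents one of the two generators of $\widetilde K(S^\ell)\cong\Z$. Then $X$ is a vector bundle over the quadric
\[ Q=G_\C/H_\C=\{x_1x_2+x_3^2+\ldots+x_{\ell+1}^2=1\}. \]
The function $g=x_1$ is a matrix coefficient of the vector representation, and its zero divisor is smooth. By proposition \ref{Homogeneous} and Theorem \ref{C} there is $k$ such that all $X_d\times\C^k$ carry complete Ricci flat metrics with Euclidean volume growth.

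The variety $X_d$ is the pullback of the bundle $X\to Q$ to
\[ Q_d=\{y_0^dx_2+x_3^2+\ldots+x_{\ell+1}^2=1\}. \]
The divisor $\{y_0=0\}\subset Q_d$ is homotopy equivalent to $S^{\ell-2}$ and has trivial normal bundle. Its complement is $\C^*\times\C^{\ell-1}$, whose fundamental group is generated by a meridian. Hence $Q_d$ is simply connected, and the Thom-Gysin sequence shows that $Q_d\simeq S^\ell$, with $H_\ell(Q_d)\cong H_{\ell-2}(\{y_0=0\})$.

The map $Q_d\to Q$ is an isomorphism on this divisor and has degree $d$ in the normal direction. So it has degree $d$ on $H_\ell$. As a hypersurface, $Q_d$ is stably parallelisable. The stable tangent bundle of $X_d\simeq S^\ell$ is therefore $d$ times the chosen generator.

The affine variety $X_d$ is the interior of a compact manifold with boundary. So $X_d\times\C^k$ is the interior of a compact manifold with simply connected boundary. Embed $S^\ell$ into it by a homotopy equivalence. The complement of a tubular neighbourhood is a simply connected h-cobordism. Thus $X_d\times\C^k$ is diffeomorphic to the normal bundle of $S^\ell$. The rank of this bundle is independent of $d$, and its stable class is $d$ times the realification of the generator. The two generators and all $d\geq1$ give all remaining classes.

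Finally, for $\ell\not\equiv0,1\bmod 8$ the realification $\widetilde K(S^\ell)\to\widetilde{KO}(S^\ell)$ is onto, so every bundle is stably complex. This completes the proof of Theorem \ref{A}. \hfill$\Box$

\end{document}
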